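\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\kb}[2]{|#1\rangle\langle#2|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{kor}[thm]{Corollary}

\title{Entanglement without Haag duality:\\ bound entangled pure states of
translationally invariant spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Keyl, Matsui, Schlingemann and Werner proved that a pure state of a spin chain
contains infinitely many distillable singlets if its half-chain algebras are not
of type I and satisfy Haag duality. They conjectured that translational
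invariance implies Haag duality. We show that translational invariance implies
neither the duality nor the conclusion of their theorem. On every spin chain we
construct a translationally invariant pure state which is not of type I, but has
positive partial transpose, so that no singlet can be distilled from any number
of copies. Its correlations between the half-chains decay at any prescribed
rate. This also refutes their conjecture that exponential clustering implies the
split property. We show further that translationally invariant pure states take
every entropy density in $[0,\log d)$, contrary to the zero-entropy-density
conjecture, and that Haag duality can fail for the unique ground state of a
translationally invariant interaction with arbitrarily fast decay.
\end{abstract}

\section{Introduction}

In finite dimensions every entangled pure state can be distilled. For the two
halves of an infinite spin chain, Keyl, Matsui, Schlingemann and Werner
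\cite[Thm.~4.9]{KMSW} found a much stronger statement. If the half-chain von
Neumann algebras of a pure state are not of type I, then one copy of any normal
state yields infinitely many singlets and violates the CHSH inequality
maximally. Their hypothesis is Haag duality, which says that each of the two
algebras is the commutant of the other. Later refinements \cite{LSWW} keep this
hypothesis.

Three conjectures on translationally invariant pure states accompany the theorem
\cite[Secs.~5.1, 5.3]{KMSW}: only the types I$_\infty$ and III$_1$ occur, Haag
duality is automatic, and exponential decay of correlations between the
half-chains forces type I. The first was recently refuted by Liu and Yi
\cite{LY}. Proofs of the second were published in \cite{KMSW2,Moh}, but the
former contains an acknowledged error, and Liu and van Luijk \cite{LL} regard the
problem as open. They show that it is equivalent to the conjecture that such
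states have zero entropy density \cite{FHM,FZ}. The best lower bound was that the
entropy of an interval can grow at any sublinear rate \cite{FZ}.

Outside this setting Haag duality is known to fail, for example for cones in two
dimensions \cite{WW}. H.~Liu \cite{HLiu} has constructed entangled pure states
which violate no Bell inequality on a prescribed finite number of copies. The
algebras there are free group factors, which cannot arise from a spin chain.

In this paper we settle the two remaining conjectures, and we decide whether Haag
duality can be dropped from the theorem of \cite{KMSW}. The following holds for
every site dimension $d\geq2$.
\begin{itemize}
\item \emph{Bound entanglement.} There are translationally invariant pure states
which are not of type I and have positive partial transpose. No singlet can be
distilled from them, and no normal state has infinite one-copy entanglement.
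This is our main result (Theorem \ref{thm:main} and Corollary \ref{kor:main}).
\item \emph{Clustering.} In these states the correlations between the
half-chains can lie below any positive function of the distance. Hence no decay
rate implies type I. Exponential decay between an interval and \emph{both} sides
of its complement does imply it (Theorem \ref{thm:cluster}).
\item \emph{Entropy.} Every value in $[0,\log d)$ is the entropy density of a
translationally invariant pure state (Theorem \ref{thm:entropy}). In particular
the duality statement of \cite{KMSW2,Moh} is false.
\item \emph{Ground states.} Positive entropy density, and thus failure of Haag
duality, occurs for the unique ground state of a translationally invariant,
frustration-free interaction with any prescribed decay (Theorem
\ref{thm:ground}).
\end{itemize}

The common mechanism is to put a long piece of a mixed state into a coherent
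superposition of many positions. A system which purifies the piece is then almost
uncorrelated with any given local observable, while the entropy is unchanged.
This is close to the convex split technique \cite{ADJ}. The classical analogues
of our states are bilaterally deterministic processes \cite{OW}, in particular
the mixing ones of \cite{Brad,BDS}. To conceal the coherence from the two
half-chains we use data hiding \cite{DLT}, in the form developed for private
states with positive partial transpose \cite{HHHO,HPHH}.

Section \ref{sec:pre} fixes notation and gives a criterion for purity. Section
\ref{sec:type} derives the consequences of a positive partial transpose. Section
\ref{sec:chains} treats entropy, ground states and clustering. The main
construction is in Section \ref{sec:case}, which is independent of Section
\ref{sec:chains}.

\section{Preliminaries}\label{sec:pre}

Let $\A=\bigotimes_\Z M_d(\mathbb C)$, with subalgebras $\A_\Lambda$ for
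$\Lambda\subset\Z$, shifts $\tau_k$, and half-chain algebras
$\A_L=\A_{(-\infty,0)}$, $\A_R=\A_{[0,\infty)}$. A basis of $\mathbb C^d$ is
labelled by the \emph{letters} $0,\dots,d-1\in\Z/d\Z$. For a state $\omega$ and
finite $\Lambda$, the reduced density matrix is $\omega_\Lambda$. In the GNS
representation $(\Hi,\pi,\Omega)$ we put $\R_{L/R}=\pi(\A_{L/R})''$. A pure state
satisfies \emph{Haag duality} if $\R_L'=\R_R$. It is \emph{split} if one of these
factors is of type I.

A \emph{local operation} is a map $T:M_D\otimes M_D\to\A$ with
$T(A\otimes B)=T_L(A)T_R(B)$, where $T_{L/R}:M_D\to\A_{L/R}$ are unital and
completely positive. Let $\chi_D$ be the projection onto
$D^{-1/2}\sum_i\ket{ii}$. The \emph{one-copy entanglement} $E_1(\omega)$ is the
supremum of $\log_2D$ over all $D$ with $\sup_T\omega(T(\chi_D))=1$.

\begin{thm}[{\cite[Prop.~4.2, Thms.~4.9, 5.5]{KMSW}}]\label{thm:KMSW}
Let $\omega$ be pure.
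\begin{enumerate}
\item If $\omega$ is split, then $\Hi=\Hi_L\otimes\Hi_R$ with
$\R_L=\mathcal B(\Hi_L)\otimes\one$ and $\R_R=\one\otimes\mathcal B(\Hi_R)$.
\item If $\omega$ satisfies Haag duality and is not split, then $E_1=\infty$ for
all normal states. Moreover $\sup_T\omega(T(\chi_D))=1$ remains true if $T_R$ is
required to map into $\A_{[k,\infty)}$, for any $k\geq0$.
\end{enumerate}
\end{thm}

For translationally invariant $\omega$ let $S_n$ be the von Neumann entropy of
$n$ adjacent sites. The differences $S_{n+1}-S_n$ decrease to the \emph{entropy
density} $s(\omega)=\inf_nS_n/n$. The function $s$ is affine and weak$^*$ upper
semicontinuous \cite[Sec.~6.2.4]{BR}.

\begin{thm}[{\cite[Thm.~2.2]{LL}}]\label{thm:LL}
A translationally invariant pure state satisfies Haag duality if and only if its
entropy density is zero.
\end{thm}

We also use the Alicki--Fannes inequality \cite{AF}. If two states differ by at
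most $\epsilon\leq1/2$ in trace norm, their conditional entropies $S(X|Y)$ differ
by at most $4\epsilon\log\dim X+2h_2(\epsilon)$, with $h_2$ the binary entropy.

To recognize purity from finite regions, we define for a positive matrix $\rho$
and a selfadjoint matrix $A$
\[
Q(\rho,A)=\|\rho^{1/2}A\rho^{1/2}\|_1
=\max\{\tr(\Delta A):-\rho\leq\Delta\leq\rho\}.
\]

\begin{lem}\label{lem:Q}
For positive matrices of trace at most one the following holds.
\begin{enumerate}
\item[(Q1)] If $A$ acts on one tensor factor and $\rho_1$ is the restriction of
$\rho$ to it, then $Q(\rho,A)\leq Q(\rho_1,A)$.
\item[(Q2)] $|Q(\rho,A)-Q(\rho',A)|\leq2\|A\|\,\|\rho-\rho'\|_1^{1/2}$.
\item[(Q3)] Let $\rho=\sum_ip_i\rho_i$ with $p_i\geq0$ and states $\rho_i$. Let
$P_i$ be mutually orthogonal projections which commute with $A$ and satisfy
$\tr(\rho_iP_i)\geq1-\delta$. Then
$Q(\rho,A)\leq\sum_ip_iQ(\rho_i,A)+6\|A\|\delta^{1/4}$.
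\item[(Q4)] If $V$ is an isometry, then
$Q(V\rho V^*,A)^2\leq\tr\bigl(\rho\,(V^*AV)^2\bigr)$.
\end{enumerate}
\end{lem}

\begin{proof}
(Q1) follows from the variational formula and (Q4) from H\"older's inequality.
(Q2) follows from H\"older's inequality and the Powers--St{\o}rmer inequality
$\|\sqrt\rho-\sqrt{\rho'}\|_2^2\leq\|\rho-\rho'\|_1$. For (Q3) replace $\rho_i$ by
$P_i\rho_iP_i$, which changes it by at most $2\sqrt\delta$ in trace norm. Then
$Q$ is additive, since all matrices are block diagonal. Now apply (Q2) on both
sides.
\end{proof}

\begin{lem}\label{lem:pure}
Suppose that $\inf_{\Lambda,\,c\in\mathbb R}Q(\omega_\Lambda,A-c)=0$ for all $A$
in a set of selfadjoint local operators with dense span. Then $\omega$ is pure.
\end{lem}

\begin{proof}
If $\omega=(\psi_1+\psi_2)/2$ with states $\psi_i$, then $\phi=(\psi_1-\psi_2)/2$
satisfies $-\omega\leq\phi\leq\omega$ and $\phi(\one)=0$. Hence
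$|\phi(A)|\leq Q(\omega_\Lambda,A-c)$, and $\phi=0$.
\end{proof}

\section{Entanglement and von Neumann type}\label{sec:type}

A \emph{cut} is a division of $\Z$ into two half-lines. Given a cut, $\Gamma$
denotes the transposition of all sites to its left. We call $\omega$ \emph{ppt}
if $\omega_\Lambda^\Gamma\geq0$ for all finite $\Lambda$ and the cut between $-1$
and $0$. Such a pure state, if entangled, belongs to neither of the two cases of
Theorem \ref{thm:KMSW}.

\begin{prop}\label{prop:ppt}
Let $\omega$ be a pure ppt state which is not a product of states on $\A_L$ and
$\A_R$.
\begin{enumerate}
\item $\R_L$ and $\R_R$ are not of type I.
\item $\omega(T(\chi_D))\leq1/D$ for all local operations. Hence $E_1(\omega)=0$.
\item $E_1(\psi)<\infty$ for every normal state $\psi$.
\item Haag duality fails.
\item No tensor power of $\omega$ is distillable or violates the CHSH inequality.
\end{enumerate}
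\end{prop}

\begin{proof}
The functional $\omega\circ\Gamma$ extends to a state. Applying it to $X^*X$ with
$X=\sum_iA_i^TB_i$ gives
\begin{equation}\label{eq:VW}
\sum_{i,j}\omega(A_jA_i^*B_i^*B_j)\geq0,\qquad A_i\in\A_L,\ B_i\in\A_R.
\end{equation}
By Kaplansky's theorem this extends to $\R_L$ and $\R_R$. If $\omega$ were split,
we would have a Schmidt decomposition $\Omega=\sum_i\lambda_ie_i\otimes f_i$ with
$\lambda_1,\lambda_2>0$. For $A_i=\kb{e_i}{e_1}$ ($i=1,2$), $B_1=\kb{f_1}{f_2}$
and $B_2=-\kb{f_1}{f_1}$ the sum in (\ref{eq:VW}) equals $-2\lambda_1\lambda_2$.
This proves item 1.

Let $A\in\A_L$ and $B\in\A_R$. A completely positive map stays completely
positive if it is composed with transpositions on both sides. Hence the
functional $Y\mapsto\omega(A^*B^*T(Y)AB)$ on $M_D\otimes M_D$ has positive
partial transpose. The partial transpose of $\chi_D$ has norm $1/D$, so
\[
\|\pi(T(\chi_D))^{1/2}\pi(AB)\Omega\|^2\leq\|A\|^2\|B\|^2/D .
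\]
This contains item 2. The vectors $\pi(AB)\Omega$ span a dense subspace.
Therefore $\sup_T\psi(T(\chi_D))\to0$ as $D\to\infty$ for every normal $\psi$,
which is item 3. Item 4 now follows from Theorem \ref{thm:KMSW}.

Finally, all tensor powers of $\omega$ are ppt and so satisfy (\ref{eq:VW}).
Verch and Werner \cite{VW} proved that a state satisfying (\ref{eq:VW}) is not
distillable and obeys the CHSH inequality.
\end{proof}

\section{Entangled spin chains}\label{sec:chains}

\subsection{Translational invariance}

We begin with the simplest form of the mechanism described in the introduction.
Pure states are known to be dense among all translationally invariant states
\cite{FNW}. This remains true under a lower bound on the entropy.

\begin{thm}\label{thm:entropy}
Let $0\leq h<\log d$, and let $\mathcal S_h$ be the compact set of
translationally invariant states with $s\geq h$. The pure states with $s=h$
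contain a dense $G_\delta$ subset of $\mathcal S_h$.
\end{thm}

The range is optimal, since only the tracial state has $s=\log d$. For $h>0$ all
these pure states violate Haag duality, by Theorem \ref{thm:LL}.

\begin{proof}
Fix a selfadjoint local $A$ and $\epsilon>0$. Consider the set of
$\omega\in\mathcal S_h$ with $s(\omega)<h+\epsilon$, and the set of those with
$Q(\omega_\Lambda,A-c)<\epsilon$ for some $\Lambda$ and $c$. Both are open. By
Baire's theorem and Lemma \ref{lem:pure} it suffices to show that both are dense.
Let $\phi\in\mathcal S_h$, and let $\phi_m$ be its restriction to $m$ sites.

Write $\phi_m$ as a mixture of pure states, repeat each of them periodically, and
average over translations. The resulting mixture has $s=0$ and tends to $\phi$ as
$m\to\infty$. A convex combination of it with $\phi$ has $s=h$. So the first set
is dense.

For the second set we may assume $s(\phi)>h$, after mixing in the tracial state.
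Let $K$ be a multiple of $m$, let $\sigma=\phi_m^{\otimes M}$, and define an
isometry from $mM$ sites to $P=mM+K$ sites by
\[
V\xi=K^{-1/2}\sum_{p=0}^{K-1}\ket{0^p1}\otimes\xi\otimes\ket{0^{K-1-p}} .
\]
The summands are orthogonal because the position of the first letter $1$
determines $p$. Let $\psi$ be the periodic product of copies of $V\sigma V^*$,
and let $\omega$ be the average of its $P$ translates. Then
$s(\omega)=MS(\phi_m)/P\geq s(\phi)\,mM/P$.

Let $A'$ be a translate of $A$ which lies in one period, at distance more than
$K$ from both ends. Then $V^*A'V$ is the average of $K$ consecutive translates of
$A$. Its mean $c$ in $\sigma$ does not depend on the position of $A'$, because
$m$ divides $K$, and $c=\phi(A)+O(1/m)$. Its variance is $O(m/K)$. By (Q1) and
(Q4), all but a fraction $O(K/P)$ of the translates $\psi'$ of $\psi$ satisfy
$Q(\psi'_\Lambda,A-c)=O(\sqrt{m/K})$ for large $\Lambda$. The constants depend
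only on $A$.

Two distinct translates of $\psi$ differ on some local observable. By the law of
large numbers they can be distinguished, with arbitrarily small error, by
averaging that observable along $P\Z$ far from the support of $A$. Using disjoint
regions for different pairs, we obtain projections as in (Q3) with arbitrarily
small $\delta$. Hence
\[
\inf_\Lambda Q(\omega_\Lambda,A-c)=O\bigl(\sqrt{m/K}+K/P\bigr).
\]
The computation of the mean also gives $\omega(B)=\phi(B)+O(1/m+K/P)$ for every
local $B$. It remains to choose $m$, then $K$, then $M$ large.
\end{proof}

\subsection{Ground states}

One might hope that Haag duality holds at least for unique ground states. As in
\cite{KMSW}, a ground state is any state $\psi$, invariant or not, with
$\psi(A^*[H,A])\geq0$ for all local $A$.

\begin{thm}\label{thm:ground}
For every positive function $f$ there is a translationally invariant interaction
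$\Phi$, supported on intervals and satisfying
$0\leq\Phi(\Lambda)\leq f(|\Lambda|)$, such that $H=\sum_\Lambda\Phi(\Lambda)$ has
exactly one ground state $\omega$. This state is translationally invariant and
pure, $\omega(\Phi(\Lambda))=0$ for all $\Lambda$, and $s(\omega)\geq(\log2)/18$.
\end{thm}

Thus $\omega$ violates Haag duality and is not split. The theorem also refutes
the last assertion of the local-ground-state dichotomy conjectured in
\cite[Sec.~1]{LY}, according to which a unique frustration-free ground state of
an exponentially decaying interaction obeys an area law.

The state is a uniform superposition of classical configurations, as in
\cite{RK}. The configurations carry data from a uniquely ergodic system of
positive entropy, built in the manner of \cite{Gri}.

We first define sets $\mathcal C_n$ of binary words of length $L_n$, with $L_n$
and $|\mathcal C_n|$ powers of two. Let $\mathcal C_0=\{0,1\}$. Consider the
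concatenations of $2M$ words of $\mathcal C_n$ in which all words of
$\mathcal C_n$ occur equally often on the odd places, and likewise on the even
places. If $M$ is a large power of two, there are $|\mathcal C_n|^{2M(1-o(1))}$
of them. We can therefore choose $\mathcal C_{n+1}$ among them so that
$|\mathcal C_n|>2^{L_n/2}$ holds for all $n$.

Let $z$ be a $2$-adic integer and $v$ the $2$-adic valuation. A \emph{bond of
level $i\geq0$} is a pair $\{k,k+6\cdot2^i\}$ of integers with
$k\equiv z+2^i \bmod 2^{i+2}$. Every integer $k\neq z$ belongs to exactly one
bond, of level $v(k-z)$. A \emph{description} consists of $z$ and binary
sequences $a,w,b$ such that
\begin{itemize}
\item $a_k\equiv v(k-z)\bmod2$ for $k\neq z$;
\item $w_{[k,k+L_n)}\in\mathcal C_n$ whenever $k\equiv z\bmod L_n$;
\item $b_k+b_{k'}=1$ for every bond $\{k,k'\}$.
\end{itemize}
The $k$-th \emph{unit} is the word $110a_k0w_k0$ followed by $b_k$ zeros. Let
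$\Sigma$ be the compact, shift invariant set of all configurations obtained by
concatenating the units of a description.

The units start exactly at the occurrences of $11$. Moreover $z$ is determined by
any half-line of $a$. Indeed, if $v(z-z')=i$, then $v(k-z)=i+1$ implies
$v(k-z')=i$. So a configuration determines its description up to renumbering, and
by compactness every bond is recognized from finitely many letters.

To \emph{flip} a bond $\{k,k'\}$ with $k<k'$ means to exchange $b_k$ and
$b_{k'}$. This moves the units $k+1,\dots,k'$ by one site and leaves the others
in place.

\begin{lem}\label{lem:rigid}
If $x,x'\in\Sigma$ agree outside a finite set and $z\notin\Z$ for $x$, then they
differ by finitely many flips.
\end{lem}

\begin{proof}
Number the units so that they agree far to the left. Then $z=z'$, and so $a=a'$.
The numberings also agree far to the right, since a half-line determines $z$. For
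large $n$ the sequences $w,w'$ thus differ in at most two adjacent words of
$\mathcal C_n$. These have places of different parity, so the counting condition
in $\mathcal C_{n+1}$ gives $w=w'$. Finally $b$ and $b'$ differ on finitely many
bonds.
\end{proof}

For an interval $\Lambda$ and $x\in\Sigma$ let
$\xi_{\Lambda,x}=\sum_{x'}\ket{x'_\Lambda}$, summed over all $x'$ which agree with
$x$ outside $\Lambda$ and differ from it by finitely many flips. Let $P_\Lambda$
project onto the span of these vectors. Then $P_{\Lambda'}\leq P_\Lambda$ for
$\Lambda\subset\Lambda'$. We put
\[
\Phi(\Lambda)=\min\{f(|\Lambda|),e^{-|\Lambda|}\}\,(\one-P_\Lambda),
\]
and say that $\psi$ has \emph{zero energy} if $\psi(P_\Lambda)=1$ for all
$\Lambda$.

\begin{lem}\label{lem:zero}
There is exactly one zero energy state $\omega$. It is translationally invariant
and pure, and $s(\omega)\geq(\log2)/18$.
\end{lem}

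\begin{proof}
\emph{Existence.} Let $\Lambda=[0,9L_n)$. For each word of $\mathcal C_n$ choose
$x\in\Sigma$ in which unit $0$ starts at site $0$ and $w_{[0,L_n)}$ is that word.
In every term of $\xi_{\Lambda,x}$ unit $0$ starts at site $0$ or $1$, so the word
can be read off. Hence $\tr P_\Lambda\geq2^{L_n/2}$. Repeat
$P_\Lambda/\tr P_\Lambda$ periodically and average over translations. Any limit
point as $n\to\infty$ has zero energy, and it has $s\geq(\log2)/18$ by
semicontinuity.

\emph{The diagonal is shift invariant.} Let $\psi$ have zero energy. Its diagonal
is a probability measure $\mu$ on $\Sigma$. If $x,x'$ differ by finitely many
flips, the bonds involved are recognized inside every large $\Lambda$. All
vectors in the range of $P_\Lambda$ then have equal components at $x_\Lambda$ and
$x'_\Lambda$, so
\begin{equation}\label{eq:flip}
\psi_\Lambda\ket{x_\Lambda}=\psi_\Lambda\ket{x'_\Lambda}.
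\end{equation}

Fix $m$. Each unit is moved by at most $2(m+1)$ bonds of level $\leq m$. Label
each such bond by the site at which its left unit would start if all bonds of
level $\leq m$ had $b=0$ at their left end. The labels are locally determined and
are unchanged by flips of level $\leq m$. The maps ``flip the bond with label
$j$, if there is one'' are therefore commuting involutions, and they preserve
$\mu$ by (\ref{eq:flip}). So $\mu$ is unchanged if all bonds of level $\leq m$ are
flipped independently with probability $1/2$.

Under this operation only $O(m)$ consecutive units can meet a fixed finite
window. Bonds of level $i$ have length $6\cdot2^i$ and period $4\cdot2^i$. For
large $m$, each level $i\in(m/2,m]$ thus has a bond which strictly encloses all
these units. The flips of these bonds translate the units rigidly by a binomial
random variable, whose law changes by $O(m^{-1/2})$ under a shift by one. Letting
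$m\to\infty$ shows that $\mu$ is shift invariant.

\emph{The diagonal is unique.} Condition on a unit starting at site $0$ and give
it the number $0$. The resulting law $\nu$ of $(z,a,w,b)$ determines $\mu$ and is
invariant under the shift of the numbering. Hence $z$ is Haar distributed. In
particular $z\notin\Z$ almost surely, and $z$ determines $a$.

Consider a function of finitely many digits of $z$ and letters of $w$. By the
counting condition, its average along a word of $\mathcal C_{n+1}$ is independent
of that word up to $O(1/L_n)$. So the law of $(z,w)$ is unique. Flips of bonds
$\{k,k'\}$ with $0\leq k<k'$ do not move unit $0$ and therefore preserve $\nu$. By
shift invariance this holds for all bonds. Given $(z,w)$, the bonds thus carry
independent fair bits, and $\mu$ is unique.

\emph{The diagonal determines $\psi$.} Let $u,u'$ be words on an interval
$\Lambda_0$. For $x$ with $x_{\Lambda_0}=u$ let $x'$ arise by substituting $u'$.
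For $\Lambda\supset\Lambda_0$ we have
\[
\langle u|\psi_{\Lambda_0}|u'\rangle=\int_{x_{\Lambda_0}=u}
\frac{\langle x_\Lambda|\psi_\Lambda|x'_\Lambda\rangle}
{\langle x_\Lambda|\psi_\Lambda|x_\Lambda\rangle}\,d\mu(x).
\]
By positivity of $\psi_\Lambda$ the integrands are bounded in $L^2(\mu)$. If
$x'\notin\Sigma$, they vanish for large $\Lambda$. If $x'\in\Sigma$, they almost
surely equal one for large $\Lambda$, by Lemma \ref{lem:rigid} and
(\ref{eq:flip}). Hence the left side is
$\mu\{x:x_{\Lambda_0}=u,\ x'\in\Sigma\}$, and $\psi$ is unique. It is pure because
the zero energy states form a face.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ground}]
The state $\omega$ is a ground state because it has zero energy. The ground
states form a closed face \cite[Thm.~5.3.37]{BR}. So it suffices to show that a
pure ground state $\psi$ has zero energy.

Let $H_\Lambda$ be the sum of all terms of $\Phi$ which meet the interval
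$\Lambda$. A ground state minimizes the expectation of $H_\Lambda$ among the
states which agree with it outside $\Lambda$ \cite[Thm.~6.2.52]{BR}. Let $E$ be
the sum of the norms of the terms crossing a given cut. Replacing $\psi$ by
$\omega$ inside $\Lambda$ shows $\psi(H_\Lambda)\leq2E$. So $\psi$ has finite
total energy, and Lemma \ref{lem:zero} gives $\psi\circ\tau_k\to\omega$ as
$k\to\pm\infty$.

Given $\epsilon>0$, choose $c$ such that the terms of length greater than $c$
contribute at most $\epsilon$ to $E$. Take adjacent intervals
$C_1,B_1,M,B_2,C_2$ with $|C_i|=c$ and $|B_i|=b$. Put $B=B_1\cup B_2$,
$C=C_1\cup C_2$ and $\Lambda=B\cup M$. In the state $\omega$, strong subadditivity
gives
\[
I(M:C|B)=S(C|B)-S(C|\Lambda)\leq2(S_{b+c}-S_b)-2c\,s(\omega),
\]
which tends to zero as $b\to\infty$, uniformly in $M$. By the theorem of Fawzi
and Renner \cite{FR}, some channel from $B$ to $\Lambda$ maps $\omega_{B\cup C}$
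to within $2\sqrt{I(M:C|B)}$ of $\omega_{\Lambda\cup C}$ in trace norm. Fix $b$ so
that this error is at most $\epsilon$.

Pure states are clustering \cite[Thm.~2.6.10]{BR}. By moving $C_1\cup B_1$ far to
the left and then $B_2\cup C_2$ far to the right, we therefore get
$\|\psi_{B\cup C}-\omega_{B\cup C}\|_1\leq\epsilon$. Starting from $\psi$, discard
$M$ and apply the channel. Then measure $P_\Lambda$, and prepare $\omega_\Lambda$
if the outcome is $0$. This last step leaves $\omega$ unchanged. The resulting
state $\psi'$ thus agrees with $\psi$ outside $\Lambda$, satisfies
$\psi'(P_\Lambda)=1$, and is within $2\epsilon$ of $\omega$ on $\Lambda\cup C$.
Consequently
\[
\psi(H_\Lambda)\leq\psi'(H_\Lambda)\leq(4E+2)\epsilon .
\]
Since $\epsilon$ is arbitrary and $\Lambda$ can contain any given interval, $\psi$
has zero energy.
\end{proof}

\subsection{Cluster properties}

The clustering conjecture of \cite{KMSW} concerns observables on opposite
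half-chains, and we refute it in the next section. It becomes true if one
observable may lie on both sides of the other. For finite chains this two-sided
condition implies an area law \cite{BH}. On the infinite chain there is a short
argument.

\begin{thm}\label{thm:cluster}
Let $\omega$ be translationally invariant and pure, and let $C,M>0$. Assume
\[
|\omega(AB)-\omega(A)\omega(B)|\leq Ce^{-Mk}\|A\|\|B\|
\]
whenever $A\in\A_{[p,q]}$ and $B\in\A_{\Z\setminus[p-k,q+k]}$. Then $\omega$ is
split.
\end{thm}

\begin{proof}
Let $X$ be an interval of length $n$, and let $Y$ be $X$ enlarged by $k=cn$ sites
on each side. The GNS space is the tensor product of the space of $Y$ with a
space on which $\A_{Y^c}$ acts irreducibly. Expanding in the matrix units of $X$
shows that the state on $X\cup Y^c$ is within $Cd^{2n}e^{-Mk}$ of the product of
its marginals. For a large fixed integer $c$, the Alicki--Fannes inequality gives
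$I(X:Y^c)=o(n)$. On the other hand, purity gives
\[
I(X:Y^c)=S(X)+S(Y)-S(Y\setminus X)\geq S_n+S_{n+2k}-2S_k=2n\,s(\omega)+o(n).
\]
Thus $s(\omega)=0$, and Haag duality holds by Theorem \ref{thm:LL}. If $\omega$
were not split, Theorem \ref{thm:KMSW} would give almost perfect singlets between
$\A_L$ and $\A_{[k,\infty)}$ for every $k$. This contradicts the assumption.
\end{proof}

\section{Case study: A bound entangled pure state}\label{sec:case}

We now come to the main result.

\begin{thm}\label{thm:main}
Let $d\geq2$, $h<\log d$, and let $f:\{0,1,\dots\}\to(0,\infty)$ be arbitrary.
There is a translationally invariant pure state $\omega$ with the following
properties.
\begin{enumerate}
\item $\omega$ is ppt.
\item $|\omega(AB)-\omega(A)\omega(B)|\leq f(k)\|A\|\|B\|$ for all $k\geq0$,
$A\in\A_L$ and $B\in\A_{[k,\infty)}$.
\item Each site is maximally mixed, and $s(\omega)>h$.
\end{enumerate}
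\end{thm}

A translationally invariant pure state which factorizes across a cut is a product
of pure one-site states. Item 3 excludes this, so Proposition \ref{prop:ppt}
applies.

\begin{kor}\label{kor:main}
The half-chain algebras of $\omega$ are not of type I and violate Haag duality.
No normal state has infinite one-copy entanglement. No tensor power of $\omega$
is distillable or violates the CHSH inequality.
\end{kor}

The condition $f>0$ cannot be relaxed, since exact factorization at some distance
implies the split property \cite[Prop.~5.7]{KMSW}.

For the proof we may assume that $f$ is non-increasing. We start from the tracial
state and modify it on longer and longer random blocks. In each block we apply a
superposition of cyclic shifts to smaller blocks, which gives purity in the
limit. The phase of the superposition is random and is stored in a \emph{shield}
spread over both ends of the block, which keeps the state ppt. The shield is in
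turn encrypted with a classical key, which gives the decay of correlations.

\subsection{Walls and blocks}

Let $x=(x_i)_{i\in\Z}$ be independent uniform letters. A \emph{tag} is an
occurrence of the pattern
\[
1\,1\,0*0*0*0 .
\]
The three stars are arbitrary letters. We call their positions the first, middle
and last \emph{free site}. Two tags cannot overlap. Hence changing the letter on a
free site neither creates nor destroys a tag. A \emph{run} is a maximal string of
adjacent tags.

We will choose $1=\ell_0<\ell_1<\dots$ and $0=N_0<N_1<\dots$ with
\begin{equation}\label{eq:growth}
\ell_n\geq3N_{n-1}+20\ell_{n-1}.
\end{equation}
An \emph{$n$-wall} is a run of at least $\ell_n$ tags. An \emph{$n$-block}, or
block of level $n$, is the interval $I$ between two consecutive $n$-walls. It is
\emph{short} if $|I|\leq N_n$. Its \emph{flanks} are the $\ell_n$ tags next to it
on each side, and $\tilde I$ is the union of $I$ and its flanks.

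Given the flanks, $I$ is an $n$-block exactly if $x_I\in\mathcal W_{n,|I|}$. Here
$\mathcal W_{n,L}$ is the set of words of length $L$ which neither begin nor end
with a tag and do not contain $\ell_n$ adjacent tags. Given the $n$-walls and
their letters, the contents of the $n$-blocks are independent and uniform on these
sets. Any two blocks are nested or disjoint. A block which meets a wall of $I$
contains $I$ and has a higher level.

The \emph{type} $t$ of a short $n$-block consists of $n$, $|I|$, the letters on
the last free sites of the left flank, and those on the first free sites of the
right flank. Each level has finitely many types. Let $\Pi_t$ project onto the span
of $\mathcal W_{n,|I|}$. By induction on $n$ we will construct density matrices
$\rho_t$ on $I$ and numbers $\gamma_t\in(0,1]$ such that
\begin{equation}\label{eq:ind}
\rho_t=\Pi_t\rho_t\Pi_t,\qquad
\rho_t^\Gamma\geq\gamma_t\Pi_t\quad\text{for every cut.}
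\end{equation}

Let $\omega_n^x$ be the product state which is $\rho_t$ on each maximal member of
the family of short blocks of level $\leq n$, and $\kb{x_i}{x_i}$ on every other
site. If an interval is a short block on several of these levels, the highest one
is used. The state $\omega_n=\E\,\omega_n^x$ is translationally invariant, and it
is ppt by (\ref{eq:ind}). Note that $\omega_0$ is the tracial state.

For a short $n$-block $I$ of type $t$, let $\sigma_t$ be the restriction of
$\omega_{n-1}^x$ to $I$, averaged over $x_I\in\mathcal W_{n,|I|}$. It depends only
on $t$. It satisfies (\ref{eq:ind}) if the lower levels do, because the partial
transpose of each term dominates a positive multiple of $\kb{x_I}{x_I}$.

\emph{For odd $n$ we put $\rho_t=\sigma_t$.} These levels do not change the state.
They serve as a buffer in the proof of Lemma \ref{lem:ppt}.

\subsection{The states on the blocks}

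Let $n\geq2$ be even, $j=n-2$ and $K=d^n$. The following notions depend only on
the levels below $n$.
\begin{itemize}
\item A \emph{cell} is a maximal short block of level $\leq j$.
\item A site is \emph{exposed} if it lies in no short block of level $\leq n-1$.
Each tag and each $0$-block is either wholly exposed or not at all.
\item A \emph{candidate} is a short $j$-block which lies in a short
$(n-1)$-block and whose two walls have at most $N_j$ tags each.
\end{itemize}

Now let $I$ be an $n$-block, and number its exposed tags from left to right. The
middle free sites of the even-numbered ones are called \emph{registers}. The
following disjoint sets are called \emph{shares}:
\begin{itemize}
\item the middle free site of each odd-numbered exposed tag in $I$;
\item the groups of five sites obtained by dividing each exposed $0$-block in $I$
from the left, ignoring a remainder;
\item the first free site of each of the tags number $\ell_{n-1}+1,\dots,\ell_n$
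of the right flank, counted from $I$, and the last free site of each
corresponding tag of the left flank.
\end{itemize}
The \emph{value} of a share is the sum of its letters modulo $d$. Neither
registers nor shares enter the type of a block of lower level.

\begin{lem}\label{lem:share}
Given the positions of all tags and all letters outside a share, its value is
uniformly distributed. Moreover there is a number $g$, depending only on
$\ell_{n-1}$ and $N_{n-1}$, such that every subinterval of $\tilde I$ of length
$g$ contains a share.
\end{lem}

\begin{proof}
The first claim is clear for free sites. For a group of five sites, let $\chi$ be
a nontrivial character of $\Z/d\Z$. We must show that $\chi(\text{value})$ sums to
zero over the fillings for which no tag meets the group. By inclusion and
exclusion it suffices to sum over the fillings with tags at a prescribed set of
positions. Disjoint tags fix at most four consecutive letters. So one of the five
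letters is unconstrained, and the sum over it vanishes.

The block $I$ consists of exposed tags, exposed $0$-blocks, and blocks of length
at most $N_{n-1}$. Pieces of the last two kinds are separated by exposed tags.
There is a share in one of any two consecutive exposed tags, in any nine
consecutive sites of an exposed $0$-block, and in every flank tag beyond the first
$\ell_{n-1}$. This gives the second claim.
\end{proof}

The shields are provided by the next lemma, which is proved in Appendix
\ref{sec:app}.

\begin{lem}\label{lem:shield}
For all $K$ and $\delta>0$ there are $m$, states $\eta_0,\dots,\eta_{K-1}$ and a
diagonal state $\eta$ on a row of $2m$ sites such that
\begin{enumerate}
\item $\eta_k^\Gamma\geq0$ for every cut;
\item $\pm(\eta_k^\Gamma-\eta)\leq\delta\eta$ for the cut in the middle;
\item $\tr(\eta_kP_k)\geq1-\delta$ for some mutually orthogonal projections $P_k$.
\end{enumerate}
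\end{lem}

We apply it with a $\delta\leq1/n$ which is fixed in Lemma \ref{lem:ppt} and
depends only on the lower levels. Then we put
\[
a=2m+n,\qquad r_n=2ag,\qquad\epsilon_n=2^{-n}f(2r_n)/5,
\]
and choose an integer $u$ with $d^{2a}2^{-u/2}\leq\epsilon_n$. \emph{All these
numbers are fixed before $\ell_n$ and $N_n$.}

Call $I$ \emph{active} if it is short and has at least $4au+a$ registers. In this
case we assign registers as follows, working inwards from the two ends:
\[
\underbrace{X}_{2au}\quad\underbrace{\text{left shield}}_{m}\quad
\underbrace{\text{control}}_{n}\quad\cdots\cdots\quad
\underbrace{\text{right shield}}_{m}\quad\underbrace{Y}_{2au}.
\]
The $a$ shield and control sites are the \emph{ancillas}. The control has Hilbert
space $\mathbb C^K$. We arrange the letters on $X$ and on $Y$ in $2a\times u$
matrices, number the shares from left to right, and define the \emph{key}
$\kappa\in(\Z/d\Z)^{2a}$ by
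\[
\kappa_i=\sum_{l=1}^uX_{il}Y_{il}
+\sum_{q\equiv i\bmod2a}(\text{value of share number }q).
\]
Let $W_\kappa$ be the corresponding Weyl operator on the ancillas. It is a product
of one-site unitaries. Averaging $W_\kappa\,\cdot\,W_\kappa^*$ over all keys
replaces the ancillas by the maximally mixed state.

The candidates between the control and the right shield are called
\emph{movable}. Let $U$ be the unitary which, for each type, permutes the movable
cells of that type cyclically in their order on the line. Let $\sigma^x$ be the
restriction of $\omega_j^x$ to $I$ without the ancillas. It commutes with $U$. For
$k=0,\dots,K-1$ define isometries which adjoin the control,
\[
V_k=K^{-1/2}\sum_{p=0}^{K-1}e^{2\pi ikp/K}\,U^p\otimes\ket p,
\]
and put
\[
R^x=\frac1K\sum_kV_k\sigma^xV_k^*\otimes\eta_k,\qquad
\rho^x=W_\kappa R^xW_\kappa^*,\qquad
\bar\sigma^x=\sigma^x\otimes d^{-a}\one .
\]
Tracing out the ancillas from $R^x$ gives $\sigma^x$. If $I$ is not active, let
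both $\rho^x$ and $\bar\sigma^x$ be the restriction of $\omega_j^x$ to $I$. Since
level $n-1$ is odd, the average of $\bar\sigma^x$ over $x_I\in\mathcal W_{n,|I|}$
is $\sigma_t$. We define
\[
\rho_t=\Bigl(1-\frac1n\Bigr)\frac1{|\mathcal W_{n,|I|}|}\sum_{x_I}\rho^x
+\frac1n\,\sigma_t .
\]

The \emph{skeleton} of $x$ in $I$ consists of $I$, the cells in $I$ with their
levels, and the letters on $\tilde I$ outside cells and ancillas. It determines
$\rho^x$. By (\ref{eq:ind}), $\rho^x$ is supported on words with the same skeleton
as $x$. In particular $\rho_t=\Pi_t\rho_t\Pi_t$.

\subsection{Partial transposes}

The following lemma completes the induction for (\ref{eq:ind}), since the term
$\sigma_t/n$ supplies the strict lower bound.

\begin{lem}\label{lem:ppt}
If $\delta$ is small enough, depending only on $K$ and the levels $\leq j$, then
$\sum_{x_I}(\rho^x)^\Gamma\geq0$ for every cut.
\end{lem}

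\begin{proof}
Fix the cut and the flanks, and write $N=N_j$. Call $x$ \emph{inner} if $I$ is
active and the cut separates the left shield from the right shield. If $I$ is not
active, $(\rho^x)^\Gamma\geq0$ by (\ref{eq:ind}). If $I$ is active and $x$ is not
inner, the control and all movable cells lie on one side of the cut. Then
$(\rho^x)^\Gamma\geq0$ by (\ref{eq:ind}) and item 1 of Lemma \ref{lem:shield}. It
remains to treat the sum over inner $x$.

Let $J$ be the movable cell divided by the cut, or the empty set if there is none.
Write $\sigma^x=\sigma_1\otimes\rho_J\otimes\sigma_0$, where $\sigma_1$ belongs to
the other movable cells, and put $\hat\sigma^x=\sigma_1\otimes\one\otimes\sigma_0$.
We claim that
\begin{equation}\label{eq:beta}
\pm(V_k\sigma^xV_k^*)^\Gamma\leq\beta\,(\hat\sigma^x\otimes K^{-1}\one)^\Gamma,
\end{equation}
where $\beta$ depends only on $K$ and the levels $\leq j$.

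Each cycle of $U$ is a product of a permutation on the left of the cut, one on the
right, and at most two exchanges of cells. An exchange is a sum of at most
$d^{2N}$ products of matrix units. If there are $q$ types on level $j$, then $U$
is thus a sum of at most $d^{4Nq}$ contractions which factorize across the cut.
Since $U$ commutes with $\sigma^x$, we have
$V_k\sigma^xV_k^*=\sigma_1^{1/2}Z\sigma_1^{1/2}\otimes\sigma_0$ with
\[
Z=\frac1K\sum_{p,p'}e^{2\pi ik(p-p')/K}\,
\rho_J^{1/2}U^{p-p'}\rho_J^{1/2}\otimes\kb p{p'} .
\]
Expanding also $\rho_J^{1/2}$ in matrix units gives
$\|Z^\Gamma\|\leq Kd^{4N(qK+1)}$. Now $Z$ is selfadjoint, $\sigma_1$ factorizes
across the cut, and $\sigma_0^\Gamma\geq0$. This proves (\ref{eq:beta}).

Define the positive operator
\[
T^x=\bigl(W_\kappa(\sigma^x\otimes K^{-1}\one\otimes\eta)W_\kappa^*\bigr)^\Gamma,
\]
and define $\hat T^x$ in the same way from $\hat\sigma^x$. The average of
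$V_k\sigma^xV_k^*$ over $k$ is $\sigma^x\otimes K^{-1}\one$. Moreover
$\pm A\leq A'$ and $\pm B\leq B'$ imply $\pm A\otimes B\leq A'\otimes B'$. Hence
(\ref{eq:beta}) and item 2 of Lemma \ref{lem:shield} give
\begin{equation}\label{eq:lower}
(\rho^x)^\Gamma\geq T^x-\delta\beta\,\hat T^x .
\end{equation}

If $J$ is empty, $\hat T^x=T^x$. Otherwise let $x'$ arise from $x$ by an arbitrary
change of the letters in $J$. A run of $x'$ which meets $J$ has fewer than
$3N\leq\ell_{n-1}$ tags. So the $(n-1)$-walls are unchanged, and $J$ still lies in
the same short $(n-1)$-block. Therefore $x'_I\in\mathcal W_{n,|I|}$, and $x'$ has
the same exposed sites, registers and key as $x$. In particular it is inner. The
cells outside $J$ and their types are also unchanged.

Thus $T^{x'}$ differs from $\hat T^x$ only in the tensor factor on $J$. By
(\ref{eq:ind}) this factor is at least $\gamma^N\kb{x'_J}{x'_J}$, where $\gamma$
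is the least $\gamma_t$ on the levels $\leq j$ (and $\gamma=1$ if $j=0$). Summing
over $x'_J$ gives $\hat T^x\leq\gamma^{-N}\sum_{x'}T^{x'}$. Each $x'$ arises from
at most $N^2d^N$ pairs $(J,x)$. Hence
\[
\sum_{x\text{ inner}}\hat T^x\leq\beta'\sum_{x\text{ inner}}T^x,\qquad
\beta'=1+N^2(d/\gamma)^N .
\]
By (\ref{eq:lower}), any $\delta\leq1/(\beta\beta')$ will do.
\end{proof}

\subsection{Hiding the key}

The key has two parts. The shares make the modification of a block exactly
invisible once $r_n$ adjacent sites are discarded. The inner products make it
almost invisible to product observables, by an estimate familiar from \cite{CG}.

\begin{lem}\label{lem:hide}
Let $n$ be even. Condition on the positions of all tags, and let $I$ be a short
$n$-block. Let $\phi^x$ be a state of $\A_{I^c}$ which depends only on the letters
outside $I$. Assume that it is the product of the basis states on the shares in
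the flanks with a state not depending on their letters. Let $\Delta$ be the
conditional expectation of $(\rho^x-\bar\sigma^x)\otimes\phi^x$.
\begin{enumerate}
\item If $G\subset\tilde I$ is an interval of length $r_n$, then $\Delta$ vanishes
on $\A_{G^c}$. If $G\subset I$, then also $\rho_t$ and $\sigma_t$ agree on
$\A_{I\setminus G}$.
\item If $I$ is active and $A,B$ are contractions on the two sides of a cut which
separates $X$ from $Y$, then $|\Delta(AB)|\leq\epsilon_n$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $I$ is active. Expand in the characters of the group of keys,
$W_\kappa\,\cdot\,W_\kappa^*=\sum_ve^{2\pi i\,v\cdot\kappa/d}F_v$. The maps $F_v$
are contractions for the trace norm, and $F_0(R^x)=\bar\sigma^x$. So
\[
(\rho^x-\bar\sigma^x)\otimes\phi^x
=\sum_{v\neq0}e^{2\pi i\,v\cdot\kappa/d}\,F_v(R^x)\otimes\phi^x .
\]
Here $F_v(R^x)\otimes\phi^x$ is the product of the basis states on $X$, $Y$ and
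the shares with a functional of norm at most one which does not depend on their
letters.

The interval $G$ contains $2a$ consecutive shares. For each $v\neq0$, one of them
enters $v\cdot\kappa$ with a nonzero coefficient. By Lemma \ref{lem:share},
averaging over this share annihilates the term on $\A_{G^c}$. If $G\subset I$,
only letters in $I$ are averaged. This proves item 1.

For item 2 fix all letters except $X$ and $Y$. Put $A_X=\langle X|A|X\rangle$,
$B_Y=\langle Y|B|Y\rangle$ and
$H_{XY}=\prod_{q,l}e^{2\pi i\,v_qX_{ql}Y_{ql}/d}$. The term with index $v$ is
bounded by
\[
\Bigl\|d^{-4au}\sum_{X,Y}A_XH_{XY}B_Y\Bigr\|\leq d^{-2au}\|H\| ,
\]
as one sees by writing the sum as a row times $H$ times a column. The $d\times d$
matrix $(e^{2\pi i\,v_qyy'/d})_{y,y'}$ has norm $\sqrt{d\gcd(v_q,d)}$, which is at
most $d/\sqrt2$ if $v_q\neq0$. So each of the fewer than $d^{2a}$ terms is at most
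$2^{-u/2}$.
\end{proof}

It remains to choose the scales.

\begin{lem}\label{lem:scales}
One can choose first $\ell_n$ and then $N_n$ so large that (\ref{eq:growth}) and
the following statement hold.
\begin{enumerate}
\item[(a)] With probability at least $1-1/n$, the interval $[-n,n]$ lies in a
short $n$-block whose walls have at most $N_n$ tags each.
\end{enumerate}
For even $n$ one can achieve in addition $\ell_n\geq r_n$ and the following.
\begin{enumerate}
\item[(b)] With probability at least $1-\epsilon_n$, a given cut separates $X$
from $Y$ in an active $n$-block.
\item[(c)] Outside an event of probability $1/n$, a candidate containing $[-j,j]$
is one of at least $K$ movable cells of equal type in an active $n$-block.
\item[(d)] $\E\,|\omega_n^x(A)-\omega_{n-1}(A)|\leq1/n$ for all contractions
$A\in\A_{[-n,n]}$.
\end{enumerate}
\end{lem}

\begin{proof}
For fixed $L$, an $n$-wall meets $[-L,L]$ with probability
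$p\leq(2L+9\ell_n)d^{-6\ell_n}$, which tends to zero as $\ell_n\to\infty$. Blocks
and walls are almost surely finite. So we can achieve that, with probability as
close to one as we wish, $[-L,L]$ lies in a short $n$-block whose walls have at
most $N_n$ tags.

Exposed tags and candidates do not depend on $\ell_n$ or $N_n$. Almost surely
there are infinitely many exposed tags in both directions, since $(n-1)$-walls are
exposed. By recurrence, every type of candidate which occurs does so infinitely
often. Taking $L$ large therefore gives (a), (b) and (c).

For (d), take $L\geq n+r_n$ so large that $F(x)=\omega_{n-1}^x(A)$ depends only on
the letters in $[-L,L]$. Let $\mathcal F$ be the $\sigma$-algebra generated by the
$n$-walls and their letters. If $[-L,L]$ lies in a short $n$-block of type $t$,
Lemma \ref{lem:hide} gives
\[
\omega_n^x(A)=\tr(\rho_tA)=\tr(\sigma_tA)=\E[F|\mathcal F].
\]
Let $x'$ arise by resampling the letters in $[-L,L]$. It is independent of $F(x)$,
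and with probability at least $1-2p$ it has the same $n$-walls as $x$, with the
same letters. Hence $|\E[FZ]-\E F\,\E Z|\leq4p$ for all $\mathcal F$-measurable $Z$
with $|Z|\leq1$. This means $\E\,|\E[F|\mathcal F]-\E F|\leq4p$, and (d) follows.
\end{proof}

\subsection{The limit state}

We compare states by switching on one block at a time. For a set $\mathcal D$ of
pairs (level, interval) with bounded levels, define $\omega_{\mathcal D}^x$ and
$\omega_{\mathcal D}$ like $\omega_n^x$ and $\omega_n$, using only the short blocks
which belong to $\mathcal D$.

Let $(n,I)\notin\mathcal D$. Assume that $\mathcal D$ contains all pairs of lower
level with intervals inside $I$, and no pair of higher level with an interval
containing $I$. For odd $n$, adding $(n,I)$ does not change $\omega_{\mathcal D}$.
For even $n$ it changes $\omega_{\mathcal D}$ by
\begin{equation}\label{eq:switch}
\Bigl(1-\frac1n\Bigr)\,\E\bigl[1_{\{I\text{ is a short $n$-block}\}}\,
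(\rho^x-\bar\sigma^x)\otimes\phi^x\bigr],
\end{equation}
where $\phi^x$ is the restriction of $\omega_{\mathcal D}^x$ to $I^c$. This state
satisfies the assumptions of Lemma \ref{lem:hide}. Indeed, no block of
$\mathcal D$ meets the flanks of $I$, and the shares in the flanks can only enter
the types of blocks which meet $I$.

\begin{lem}\label{lem:limit}
The states $\omega_n$ converge to a translationally invariant ppt state $\omega$,
which agrees with $\omega_n$ on every interval of length at most $\ell_{n+1}$. It
satisfies item 2 of Theorem \ref{thm:main}.
\end{lem}

\begin{proof}
Let $n$ be even and let $\Lambda$ be an interval of length at most $\ell_n$. On
$\A_\Lambda$ we pass from $\omega_{n-1}$ to $\omega_n$ by adding finitely many
pairs $(n,I)$. Since $|\tilde I|>18\ell_n$, the set $\tilde I\setminus\Lambda$
contains an interval of length $r_n$. So (\ref{eq:switch}) vanishes on
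$\A_\Lambda$. This proves the first statement.

Now let $A\in\A_L$ and $B\in\A_{[k,\infty)}$ be contractions, and consider the cut
just left of the site $\lfloor k/2\rfloor$. Fix $n'$, and let $\mathcal D$ consist
of all $(n,I)$ with $n\leq n'$ for which $\tilde I$ does not cross the cut. Then
$\omega_{\mathcal D}$ factorizes across the cut, because each side depends only on
its own letters. We reach $\omega_{n'}$ by adding the finitely many crossing pairs
with $|I|\leq N_n$, in the order of increasing level.

Consider an even level $n$. If $k\geq2r_n$, every crossing $\tilde I$ has at least
$r_n$ sites in $[0,k)$, and this level does not change the expectation of $AB$.
Suppose $k<2r_n$. For each $x$ there are at most two crossing $n$-blocks. On the
event of Lemma \ref{lem:scales}(b) there is only one, and item 2 of Lemma
\ref{lem:hide} applies to it. So this level changes the expectation by at most
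$\epsilon_n+4\epsilon_n\leq2^{-n}f(k)$.

Summing over even $n$ gives
$|\omega_{n'}(AB)-\omega_{\mathcal D}(A)\omega_{\mathcal D}(B)|\leq f(k)/3$. We
apply this also with $A=\one$ and with $B=\one$, and let $n'\to\infty$.
\end{proof}

\begin{lem}\label{lem:ispure}
The state $\omega$ is pure.
\end{lem}

\begin{proof}
Let $A$ be a selfadjoint local contraction. Take a large even $n$ such that
$A\in\A_{[-j,j]}$, where $j=n-2$. Put $c=\omega_{j-1}(A)$ and
$\Lambda=[-N_n-9\ell_n,N_n+9\ell_n]$. By (\ref{eq:growth}), $\omega$ and $\omega_n$
agree on $\A_\Lambda$.

Call $x$ \emph{good} if $[-j,j]$ lies in a movable cell $J$ of an active $n$-block
$I$, and $I$ has at least $K$ movable cells of the type of $J$. By Lemma
\ref{lem:scales}(a) for the levels $j$ and $n-1$, and by (c), this has probability
at least $1-3/j$. Hence $\omega_n$ is the sum of
$(1-1/n)\,\E[1_{\rm good}\,\rho^x\otimes\phi^x]$ and a positive functional of norm
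at most $4/j$. Here $\phi^x$ is the restriction of $\omega_n^x$ to $I^c$.

For good $x$, no string of $\ell_j$ adjacent tags meets $[-j,j]$. So $I$ and $J$
can be read from the letters in $\Lambda\setminus[-j,j]$, and then so can the whole
skeleton. Recall that $\rho^x$ is supported on words with the skeleton of $x$. The
contributions of different good skeletons are therefore supported on mutually
orthogonal projections in $\A_{\Lambda\setminus[-j,j]}$. By (Q2), (Q3) and (Q1),
\[
Q(\omega_\Lambda,A-c)\leq\E\bigl[1_{\rm good}\,Q(\rho^x,A-c)\bigr]+8j^{-1/2}.
\]

Since $W_\kappa$ commutes with $A$, we may replace $\rho^x$ by $R^x$. By item 3 of
Lemma \ref{lem:shield}, (Q3) and (Q1),
\[
Q(R^x,A-c)\leq\max_kQ(V_k\sigma^xV_k^*,A-c)+12\,n^{-1/4}.
\]
Finally, $V_k^*AV_k=K^{-1}\sum_pU^{-p}AU^p$ is the average of copies of $A$ on $K$
different cells. In the state $\sigma^x$ they are independent with mean
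$\omega_j^x(A)$. So (Q4) gives
\[
Q(V_k\sigma^xV_k^*,A-c)\leq K^{-1/2}+|\omega_j^x(A)-c| .
\]
The last term has expectation at most $1/j$, by Lemma \ref{lem:scales}(d) for the
level $j$. All the errors tend to zero as $n\to\infty$, and Lemma \ref{lem:pure}
applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem:limit} and \ref{lem:ispure} only item 3 remains. On one site
$\omega$ agrees with the tracial state $\omega_0$. Item 2 with $k=0$ then shows
that $\omega_{[-L,0]}$ is within $d^2f(0)$ of $\omega_{[-L,0)}\otimes\one/d$ in
trace norm, for every $L$. We may decrease $f$ at the outset. If $f(0)$ is small
enough, the Alicki--Fannes inequality gives $s(\omega)=\lim_L(S_{L+1}-S_L)>h$.
\end{proof}

\section{Conclusions}

Under Haag duality a pure state is either split or has infinite one-copy
entanglement. We have seen that there is a third possibility, even for
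translationally invariant qubit chains with arbitrarily weak correlations between
the half-chains: the algebras are not of type I, and yet nothing can be distilled.
Haag duality follows neither from translational invariance nor from being the
unique ground state of a rapidly decaying interaction.

Three questions remain open. The interaction in Theorem \ref{thm:ground} has
infinite range, and we do not know whether a unique ground state of a
translationally invariant finite range interaction satisfies Haag duality. We have
not determined the precise type of the factors in Theorem \ref{thm:main}. Finally,
the ppt property excludes violations of the CHSH inequality, but not of all Bell
inequalities. It would be interesting to know whether the full Bell locality found
in \cite{HLiu} can occur on a spin chain.

\appendix
\section{Construction of the shields}\label{sec:app}

We prove Lemma \ref{lem:shield}, using only the letters $0$ and $1$. The starting
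point is the flip operator twisted by a Hadamard matrix, as in \cite{HPHH}. We add
diagonal terms which give positivity for all cuts at once.

On two sites let $w=\sum_{a,b\in\{0,1\}}(-1)^{ab}\kb{ab}{ba}$. This is a real
selfadjoint unitary with trace zero. Its partial transpose
$\sum(-1)^{ab}\kb{bb}{aa}$ has modulus $\sqrt2\,e$, where
$e=\kb{00}{00}+\kb{11}{11}$.

In a row of $2l$ sites, pair the $i$-th site from the left with the $i$-th from
the right. Let $W$ be the product of $w$ over all pairs, and $E_i$ the product of
$e$ over the $i$ outermost pairs, with $E_0=\one$. Any cut divides exactly the $i$
outermost pairs for some $0\leq i\leq l$, and then $\pm W^\Gamma\leq2^{i/2}E_i$.
Put
\[
D=\sum_{i=0}^l2^{i/2}E_i+2^lE_l,\qquad
\xi=\frac D{\tr D},\qquad\xi_\pm=\frac{D\pm W}{\tr D}.
\]
Since $D$ is diagonal, the $\xi_\pm$ are states with $\xi_\pm^\Gamma\geq0$ for
every cut. For the middle cut we have $\pm W^\Gamma\leq2^{-l/2}D$, and so
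\begin{equation}\label{eq:middle}
(1-2^{-l/2})\,\xi\leq\xi_\pm^\Gamma\leq(1+2^{-l/2})\,\xi .
\end{equation}
Moreover $\tr D\leq5\cdot4^l$, which gives $\tr(\xi_+W)-\tr(\xi_-W)\geq2/5$.
Measuring $W$ on $M$ copies therefore distinguishes $\xi_+$ from $\xi_-$ with error
at most $\delta/K$, for an $M$ which does not depend on $l$.

Take $K$ groups of $M$ copies, and place all their left halves before all their
right halves, so that $m=KMl$. Let $\eta_k$ be $\xi_+$ on each copy of the $k$-th
group and $\xi_-$ on all other copies, and let $\eta=\xi^{\otimes KM}$. Every cut
induces a cut in each copy, which gives item 1. Item 3 follows by measuring $W$ on
all copies. Item 2 follows from (\ref{eq:middle}) if $l$ is large. \qed

\end{document}
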